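\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Li}{Li}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ba}{\mathbf{a}}

\begin{document}

\title[Class groups with a fixed number of ramified primes]{On the class groups of cyclic fields\\ with a fixed number of ramified primes}
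\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smith has shown that the $p$-class groups of cyclic fields of prime degree $p$ follow Gerth's extension of the Cohen--Lenstra heuristics. His argument needs the number of ramified primes to grow with the discriminant. In this article we prove the same law, unconditionally and for every $p$, in the ordering used by Gerth, in which the number $t$ of ramified primes is first fixed and only afterwards sent to infinity. For each $t$ we determine the distribution of the first $t$ layers of the class group exactly, away from an explicit set of R\'edei matrices whose density is exponentially small in $t$. We also show that this distribution holds in almost all families in which a single prime varies.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}\label{background}
Let $p$ be a prime and $\zeta$ a primitive $p$-th root of unity, and set $O:=\ZZ_p[\zeta]$ and $\pi:=\zeta-1$. We fix one of the following families $\cC$ of fields, together with an integer $u$:
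\begin{itemize}
\item $p=2$, $\cC$ comprises the imaginary quadratic fields, and $u=0$;
\item $p=2$, $\cC$ comprises the real quadratic fields, and $u=1$;
\item $p$ is odd, $\cC$ comprises the cyclic extensions of $\QQ$ of degree $p$, and $u=1$.
\end{itemize}
For $K$ in $\cC$ let $A_K$ be the Sylow $p$-subgroup of the narrow class group of $K$. A choice of generator of $\Gal(K/\QQ)$ makes $A_K$ an $O$-module, and its structure is given by the integers
\[ n_k(K):=\dim_{\FF_p}(\pi^kA_K/\pi^{k+1}A_K)\qquad (k\geq 0).\]
For $p=2$ the integer $n_k(K)$ is the `$2^{k+1}$-rank' of the class group.

If exactly $t$ primes ramify in $K$, then $n_0(K)=t-1$ by genus theory. The rest of $A_K$ is expected to be random. Gerth's extension \cite{G87a,G87b} of the heuristics of Cohen and Lenstra \cite{CL} predicts that $\pi A_K$ is isomorphic to a given finite $O$-module $A$ with probability
\[ \mu_u(A):=\frac{\prod_{i>u}(1-p^{-i})}{(\#A)^u\cdot\#\Aut_O(A)}.\]

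Gerth's evidence came from fixing $t$. Write $\cC_t(X)$ for the set of fields in $\cC$ with exactly $t$ ramified primes and conductor at most $X$, and $\Pr_{t,X}$ for proportion in this set. He computed the densities
\[ d_t(n):=\lim_{X\to\infty}{\Pr}_{t,X}(n_1(K)=n)\]
and showed that, as $t\to\infty$, they converge to the values given by $\mu_u$ (see \cite{G82,G84,G87b}).

Later progress has mostly concerned the family of all fields of bounded conductor. There Fouvry and Kl\"uners \cite{FK} found the distribution of $n_1$ for $p=2$, and Smith \cite{S1} proved the full prediction for imaginary quadratic fields. Koymans and Pagano \cite{KP1} treated odd $p$ under the generalized Riemann hypothesis, which Smith \cite{S2} then removed. These last three works use the fact that a typical conductor has about $\log\log X$ prime factors, and they give no information about the sets $\cC_t(X)$, which have density zero. Indeed, in the introduction to their work on the negative Pell equation, Koymans and Pagano \cite{KP2} remark that fixing the number of primes may well be the harder problem.

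With a bounded number of primes much less is known. The $8$-rank is governed by Frobenius elements (see Morton \cite{Mo} and Stevenhagen \cite{St}), and densities for the $16$-rank have been found in certain families with $t=2$ (see, for example, Milovic \cite{Mi} and Koymans \cite{Ko}). We know of no result on the density of the $32$-rank for any fixed $t$.

\subsection{Gerth's ordering}
Let $P(m\mid n)$ be the probability that a uniformly random $(n+u)\times n$ matrix over $\FF_p$ has right kernel of dimension $m$. Our first result establishes the prediction in the iterated limit that Gerth considered.

\begin{theorem}\label{gerth thm}
For every finite $O$-module $A$ one has
\[ \lim_{t\to\infty}\ \limsup_{X\to\infty}\ \bigl|{\Pr}_{t,X}(\pi A_K\simeq A)-\mu_u(A)\bigr|=0.\]
More precisely, there is an absolute constant $C$ such that, for all $t\geq 3$ and all integers $n_1\geq\dots\geq n_{t-1}\geq 0$, one has
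\[ \limsup_{X\to\infty}\Bigl|{\Pr}_{t,X}\bigl(n_k(K)=n_k\text{ for }1\leq k<t\bigr)-d_t(n_1)\prod_{k=1}^{t-2}P(n_{k+1}\mid n_k)\Bigr|\leq C\,(3/4)^t.\]
\end{theorem}

The error term comes entirely from a set of fields that can be described by power residue symbols. To make this precise we need some terminology.

\subsubsection{}\label{redei}
A {\it prime character} is a character of $G_\QQ$ of order $p$ whose conductor is a prime (necessarily congruent to $1$ modulo $p$). Set $r:=t-1$. Let $\alpha_1,\dots,\alpha_t$ be prime characters with distinct conductors $\ell_1,\dots,\ell_t$, and assume that the field $K$ cut out by $\alpha_1\cdots\alpha_t$ belongs to $\cC$. We define elements $\rho_{ij}$ of $\FF_p$ by
\[ \alpha_j({\rm Fr}_{\ell_i})=\zeta^{\rho_{ij}}\quad(i\neq j),\qquad \rho_{ii}:=-\sum_{j\neq i}\rho_{ij},\]
and we refer to the $(r+u)\times r$ matrix $R:=(\rho_{ij})_{i\leq r+u,\,j\leq r}$ as the {\it R\'edei matrix} of the tuple. Its right and left kernels are denoted by $W(R)$ and $W'(R)$. One has $n_1(K)=\dim W(R)$.

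\begin{definition}\label{def generic}
An $(r+u)\times r$ matrix $(b_{ij})$ over $\FF_p$ is {\it detectable} in the following cases.
\begin{itemize}
\item[(i)] $p$ is odd and $b_{ij}\neq 0$ for some distinct $i,j\leq r$.
\item[(ii)] $p=2$ and the elements $\widetilde b_{ij}:=b_{ij}+b_{ji}+b_{ti}+b_{tj}$, for distinct $i,j\leq r$, are not all equal. (If $u=0$, then $b_{ti}:=0$.)
\end{itemize}
The matrix $R$ is {\it generic} if every non-zero matrix in $W'(R)\otimes W(R)$ is detectable.
\end{definition}

In the next result we count tuples $(\alpha_1,\dots,\alpha_t)$ as above with $\ell_1<\dots<\ell_t$ and $\ell_1\cdots\ell_t\leq X$. Each field in $\cC_t(X)$ that is unramified at $p$ arises from exactly $p-1$ of them.

\begin{theorem}\label{exact thm}
Fix $t\geq 3$, a generic matrix $R$ and integers $n_1\geq\dots\geq n_{t-1}\geq 0$ with $n_1=\dim W(R)$. Let $d(R)$ be the limit, as $X\to\infty$, of the proportion of tuples with R\'edei matrix $R$. Then the proportion of tuples that have R\'edei matrix $R$ and satisfy $n_k(K)=n_k$ for $1\leq k<t$ tends to
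\[ d(R)\prod_{k=1}^{t-2}P(n_{k+1}\mid n_k).\]
\end{theorem}

This has the following consequence for the question of which modules occur as class groups.

\begin{corollary}\label{cor}
Let $p$ be odd and $r\geq 2$. Let $A$ be an $O$-module that is minimally generated by $r$ elements, is annihilated by $\pi^r$ and has a direct summand of order $p$. Then $A_K\simeq A$ for a set of fields of positive lower density among the cyclic fields of degree $p$ with $r+1$ ramified primes.
\end{corollary}

\subsection{Families with one variable prime}
Cohn and Lagarias \cite{CoLa} asked for the densities of the $2^k$-ranks in the family $\QQ(\sqrt{dq})$, where $d$ is fixed and $q$ runs over the primes. We deduce the above results from a version of this that holds for almost all $d$. The prime factors of $d$ can be drawn from sets that are subject only to the following condition.

\begin{hypothesis}\label{hyp}
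$P_1,\dots,P_r$ are finite disjoint sets of prime characters, and no two members of their union have the same conductor. If $p=2$, then the conductors in each $P_i$ lie in a single class modulo $4$.
\end{hypothesis}

Write $Y$ for the largest of these conductors. Let $\cQ(x)$ be the set of prime characters $\eta$ with conductor in $(Y,x]$ for which $\alpha_1\cdots\alpha_r\eta$ cuts out a field in $\cC$ when $\ba=(\alpha_1,\dots,\alpha_r)$ belongs to $\prod_iP_i$. This set does not depend on $\ba$. We denote the field by $K_{\ba,\eta}$ and the R\'edei matrix of $(\ba,\eta)$ by $R_{\ba,\eta}$.

\begin{theorem}\label{one prime thm}
For each $r\geq 2$ and $\varepsilon>0$ there exists an integer $n=n(p,r,\varepsilon)$ with the following property. Assume Hypothesis \ref{hyp}, that $\#P_i\geq n$ for all $i$, and that $x\geq Y^n$. Then for every generic matrix $R$ and all $n_1\geq\dots\geq n_r\geq 0$ with $n_1=\dim W(R)$, the average over $\ba$ in $\prod_iP_i$ of
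\[ \Bigl|{\Pr}_{\eta}\bigl(R_{\ba,\eta}=R,\ n_k(K_{\ba,\eta})=n_k\text{ for }1\leq k\leq r\bigr)-{\Pr}_\eta(R_{\ba,\eta}=R)\prod_{k=1}^{r-1}P(n_{k+1}\mid n_k)\Bigr|\]
is at most $\varepsilon$. Here $\Pr_\eta$ denotes proportion in $\cQ(x)$.
\end{theorem}

\begin{remark}
We rely on Smith's idea \cite{S1} that, although a single class group is out of reach, an alternating sum over a `cube' of fields can be governed by a Frobenius element. In \cite{S1} and \cite{KP1} the sums are formed from Artin pairings. These are defined only where all lower pairings behave suitably, and so the usable cubes have to be located by a combinatorial argument.

We instead use the entries of a presentation matrix of $A_K$, which are defined on every cube. This matrix is not canonical, and we choose it at random (see \S\ref{section pres}). The main step is to show that the {\it expected value} of a character of the alternating sum is governed by a Frobenius element and has mean zero (see Theorem \ref{governing}). The Cauchy--Schwarz inequality then suffices, and $k+2$ primes are enough to reach $n_{k+1}$.
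\end{remark}

\begin{remark}
We do not prove that the inner limit in Theorem \ref{gerth thm} exists. Our method gives nothing for R\'edei matrices that are not generic, or for $n_k(K)$ with $k\geq t$. In particular, it does not apply to the family studied in \cite{KP2}, in which no prime congruent to $3$ modulo $4$ ramifies.
\end{remark}

\subsection{General notation}
We regard $\zeta$ as an element of $\overline\QQ\subset\mathbb{C}$ as well as of $O$, and write $\log:\mu_p\to\FF_p$ for the logarithm to the base $\zeta$. Local invariant maps on $H^2(\QQ_v,\mu_p)$ are normalized to take values in $\FF_p$. The symbol $\EE$ denotes an average or an expectation, and $M^{\rm T}$ is the transpose of a matrix $M$.

We set $[g,h]:=ghg^{-1}h^{-1}$. The lower $p$-central series of a pro-$p$ group $G$ is given by $G^{(1)}:=G$ and $G^{(n+1)}:=(G^{(n)})^p[G,G^{(n)}]$. Subgroups are understood to be closed and cocycles to be continuous.

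Let $F$ be the free pro-$p$ group on a finite set of elements $x_\alpha$. We expand each $f$ in $F$ as a non-commutative power series in the elements $x_\alpha-1$ of $\ZZ_p[[F]]$, and for a word $w$ in the letters $\alpha$ we write $\epsilon(w;f)\in\ZZ_p$ for the corresponding coefficient and $|w|$ for the length of $w$. We use the standard fact that
\begin{equation}\label{magnus}
f\in F^{(n)}\text{ and }1\leq|w|\leq n\ \Longrightarrow\ \epsilon(w;f)\in p^{\,n-|w|}\ZZ_p.
\end{equation}
The Fox derivatives of $f$ are defined by $f-1=\sum_\alpha(\partial f/\partial x_\alpha)(x_\alpha-1)$. A $1$-cocycle $y$ of $F$ can take arbitrary values on the generators, and it satisfies $y(f)=\sum_\alpha(\partial f/\partial x_\alpha)\,y(x_\alpha)$.

\section{Random presentations of class groups}\label{section pres}

In this section we attach to each tuple of prime characters a random matrix over $O$ that presents $A_K$. Presentations of this kind, in terms of arithmetic Milnor invariants, are described by Morishita in \cite{Mor}. Random presentations of tame Galois groups are used as a heuristic model by Boston and Ellenberg \cite{BE}. In our setting the group is given, and only its presentation is random.

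\subsection{The definition}
For each prime character $\alpha$, of conductor $\ell_\alpha$, we fix a place of $\overline\QQ$ above $\ell_\alpha$. In its decomposition group we fix a Frobenius lift $\sigma_\alpha$ and an element $\tau_\alpha$ of the inertia group with $\alpha(\tau_\alpha)=\zeta$.

Let $\Sigma$ be a finite set of prime characters with distinct conductors. We write $G_\Sigma$ for the Galois group of the maximal pro-$p$ extension of $\QQ$ that is unramified outside these conductors and $\infty$, and $F_\Sigma$ for the free pro-$p$ group on $\{x_\alpha\}_{\alpha\in\Sigma}$.

\begin{definition}
A {\it presentation} for $\Sigma$ consists of a homomorphism $\theta:F_\Sigma\to G_\Sigma$ and elements $s_\alpha$ of $F_\Sigma$ such that, for each $\alpha$, the pair $(\theta(x_\alpha),\theta(s_\alpha))$ is conjugate in $G_\Sigma$ to $(\tau_\alpha,\sigma_\alpha)$.

To form the {\it random presentation}, choose independent Haar-distributed elements $g_\alpha$ of $G_\Sigma$ and set $\theta(x_\alpha):=g_\alpha\tau_\alpha g_\alpha^{-1}$. Then choose the elements $s_\alpha$ independently and Haar-uniformly in the cosets $\theta^{-1}(g_\alpha\sigma_\alpha g_\alpha^{-1})$ of $\ker\theta$.
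\end{definition}

We recall the following facts from \cite[Chapter 11]{Koch}. Every such $\theta$ is surjective. Its kernel is normally generated by the elements
\[ r_\alpha:=s_\alpha x_\alpha s_\alpha^{-1}x_\alpha^{-\ell_\alpha}\]
together with, if $p=2$, the square of a lift of a complex conjugation. If $p=2$, then any one of these relators can be omitted.

\begin{remark}\label{compat}
If $\Sigma'\subset\Sigma$, then $G_{\Sigma'}$ is the quotient of $G_\Sigma$ by the normal closure of the elements $\theta(x_\alpha)$ with $\alpha\notin\Sigma'$. Setting these $x_\alpha$ equal to $1$ therefore gives a presentation $\theta'$ for $\Sigma'$, and it maps $\ker\theta$ onto $\ker\theta'$. It follows that this operation carries the random presentation for $\Sigma$ to that for $\Sigma'$. It is also clear that the law of the random presentation is unchanged if a pair $(\tau_\alpha,\sigma_\alpha)$ is replaced by a conjugate.
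\end{remark}

\subsection{The matrix of a tuple}
Fix a presentation for $\Sigma$ and a tuple $(\alpha_1,\dots,\alpha_t)$ in $\Sigma$ as in \S\ref{redei}. Let $\chi:\ZZ_p[[F_\Sigma]]\to O$ be the ring homomorphism that sends each $x_{\alpha_i}$ to $\zeta$ and every other generator to $1$. For $i\neq j$ we set
\begin{equation}\label{entries}
M_{ij}:=\chi\Bigl(\frac{\partial s_{\alpha_i}}{\partial x_{\alpha_j}}\Bigr)=\sum_w\epsilon(w;s_{\alpha_i})\,\pi^{|w|-1},
\end{equation}
where $w$ runs over the words in $\alpha_1,\dots,\alpha_t$ that end in $\alpha_j$. We also set $M_{ii}:=-\sum_{j\neq i}M_{ij}$, with $j$ running up to $t$, and
\[ M(\alpha_1,\dots,\alpha_t):=(M_{ij})_{i\leq r+u,\ j\leq r}.\]
This matrix depends only on the induced presentation for $\{\alpha_1,\dots,\alpha_t\}$, and its reduction modulo $\pi$ is the R\'edei matrix.

\begin{proposition}\label{presentation}
For $M=M(\alpha_1,\dots,\alpha_t)$ there is an isomorphism of $O$-modules
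\[ A_K\simeq\coker(\pi M^{\rm T}:O^{r+u}\to O^r).\]
\end{proposition}

\begin{proof}
We can assume that $\Sigma=\{\alpha_1,\dots,\alpha_t\}$, so that $\chi$ is the pullback of the character $\alpha_1\cdots\alpha_t$. Let $V$ be a finite $O$-module, on which $G_\Sigma$ acts through this character, and let $Z$ be the module of cocycles $G_\Sigma\to V$ that vanish at $\theta(x_{\alpha_t})$.

Each $y$ in $Z$ defines a homomorphism $G_\Sigma\to V\rtimes\mu_p$. Every element of $V\rtimes\mu_p$ outside $V$ has order $p$, so the restriction of $y$ to the absolute Galois group of $K$ is unramified at all finite places. It therefore gives an element of $\Hom_O(A_K,V)$. The narrow Hilbert $p$-class field of $K$ has Galois group $A_K\rtimes\mu_p$ over $\QQ$, with complement generated by $\theta(x_{\alpha_t})$. Hence this map $Z\to\Hom_O(A_K,V)$ is bijective.

Now let $y$ be the cocycle of $F_\Sigma$ with $y(x_{\alpha_j})=v_j$, where $v_t=0$. Since $\ell_i\equiv 1\pmod p$ one has $y(x_{\alpha_i}^{\ell_i})=v_i$. Using also $\chi(s_{\alpha_i})-1=\pi\sum_j\chi(\partial s_{\alpha_i}/\partial x_{\alpha_j})$, we obtain
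\[ y(r_{\alpha_i})=-\pi\,y(s_{\alpha_i})+(\chi(s_{\alpha_i})-1)v_i=-\pi\sum_{j\leq r}M_{ij}v_j.\]
If $u=1$, we use the relators $r_{\alpha_1},\dots,r_{\alpha_t}$. If $u=0$, we replace $r_{\alpha_t}$ by the square of complex conjugation, on which $y$ vanishes because $\chi$ is odd. In both cases $Z$ is the kernel of $\pi M:V^r\to V^{r+u}$. These identifications are functorial in $V$, and the claim follows.
\end{proof}

\section{Cubes and governing fields}\label{section cubes}

In this section we prove the algebraic result on which our theorems rest (Theorem \ref{governing}). The proof compares the Galois groups obtained by allowing ramification at two different auxiliary primes.

\subsection{Statement of the result}
Fix an integer $k$ with $1\leq k\leq r-1$. Let $V_k$ be the additive group of $(r+u)\times r$ matrices over $O/\pi^{k+1}$, and let $\psi$ be a complex character of $V_k$. The {\it symbol} of $\psi$ is the matrix $(b_{ij})$ over $\FF_p$ for which
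\[ \psi(\pi^kE)=\zeta^{\sum_{i,j}b_{ij}E_{ij}}\]
for every matrix $E$ over $O/\pi=\FF_p$.

Let $T$ be a subset of $\{1,\dots,r\}$ of cardinality $k+1$. A {\it $T$-cube} consists of two prime characters $\alpha_i^0$ and $\alpha_i^1$ for each $i$ in $T$, and of one prime character $\alpha_i$ for each $i\leq r$ outside $T$. Its vertices are the evident $r$-tuples $\ba^\omega$ for $\omega$ in $\{0,1\}^T$. We call the cube {\it non-degenerate} if all of these characters have different conductors, and we then write $S$ for the set that they form.

Let $\eta$ be a prime character whose conductor does not occur in $S$ and for which each tuple $(\ba^\omega,\eta)$ cuts out a field in $\cC$. Given a presentation for $S\cup\{\eta\}$ we set
\[ \Pi:=\psi\Bigl(\sum_{\omega\in\{0,1\}^T}(-1)^{\sum_i\omega_i}M(\ba^\omega,\eta)\Bigr).\]
We write $m(\eta)$ for the expected value of $\Pi$ for the random presentation.

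Finally, if $\eta$ has conductor $q$, we define its {\it type} to be the element $c$ of $\FF_p^\times$ such that
\[ \inv_q(\log\eta\cup y)=c\cdot\log y(\sigma_\eta)\]
for all unramified classes $y$ in $H^1(\QQ_q,\mu_p)$. For each odd prime $q\equiv1\pmod p$ there is exactly one prime character of conductor $q$ of each type.

\begin{theorem}\label{governing}
Assume that the symbol of $\psi$ is detectable. Then $T$ can be chosen so that, for every non-degenerate $T$-cube, there exists a Galois extension $\cL$ of $\QQ$ with the following properties.
\begin{itemize}
\item[(i)] $\cL$ contains $\mu_{2p}$ and is unramified outside $p$, $\infty$ and the conductors of $S$. Its degree is bounded in terms of $p$ and $r$.
\item[(ii)] $m(\eta)$ depends only on the type $c$ of $\eta$ and on the conjugacy class of the image $\phi$ of $\sigma_\eta$ in $\Gal(\cL/\QQ)$. We denote it by $m(\phi,c)$.
\item[(iii)] For each $c$ there exist a $p$-th root of unity $\xi\neq1$ and an element $h$ of $\Gal(\cL/\QQ(\mu_{2p}))$, trivial on every quadratic subfield of $\cL$, such that $m(\phi h,c)=\xi\cdot m(\phi,c)$ for all $\phi$ that occur in (ii).
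\end{itemize}
\end{theorem}

The proof occupies the remainder of \S\ref{section cubes}.

\subsection{Reduction to a finite quotient}\label{finite quotient}
Set $F:=F_{S\cup\{\eta\}}$, let $\cN$ be the normal closure of $x_\eta$ in $F$, and set
\[ \overline F:=F/F^{(k+2)}\cN^p[\cN,\cN].\]

\begin{lemma}\label{dependence}
$\Pi$ depends only on the images in $\overline F$ of the elements $s_\alpha$ for $\alpha$ in $S$, and on the image of $s_\eta$ in $F/F^{(k+2)}\cN$.
\end{lemma}

\begin{proof}
Expand each matrix $M(\ba^\omega,\eta)$ by means of (\ref{entries}). A term $\epsilon(w;s_\alpha)\pi^{|w|-1}$ occurs at the vertex $\omega$ only if $\alpha$ and all letters of $w$ belong to $(\ba^\omega,\eta)$, and its contribution is the same at all such vertices. It therefore cancels from the alternating sum unless, for each of the $k+1$ indices $i$ in $T$, one of $\alpha_i^0$ and $\alpha_i^1$ is equal to $\alpha$ or occurs in $w$. As we work modulo $\pi^{k+1}$, we can also assume that $|w|\leq k+1$.

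Thus, in each surviving term, either $w$ does not contain $\eta$, or else $\alpha$ belongs to $S$ and $w$ has length $k+1$ and contains $\eta$ exactly once. In the second case only the class of $\epsilon(w;s_\alpha)$ modulo $p$ matters.

By (\ref{magnus}), multiplying $s_\alpha$ by an element of $F^{(k+2)}$ changes no term modulo $\pi^{k+1}$. Multiplying it by an element of $\cN$ does not change the coefficients of words without $\eta$. Finally, let $J$ be the ideal generated by $x_\eta-1$. The map $f\mapsto f-1$ is a homomorphism from $\cN$ to $J/(J^2+pJ)$. Hence multiplying $s_\alpha$ by an element of $\cN^p[\cN,\cN]$ does not change, modulo $p$, the coefficients of words that contain $\eta$ once.
\end{proof}

Let $\Gamma_\eta$ be the quotient of $G_{S\cup\{\eta\}}$ by the image of $F^{(k+2)}\cN^p[\cN,\cN]$. It does not depend on the presentation. The normal closure $N_\eta$ of $\tau_\eta$ in $\Gamma_\eta$ is an elementary abelian $p$-group, and the quotient $\Gamma_\eta/N_\eta$ is the group
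\[ \Gamma:=G_S/G_S^{(k+2)}.\]
Let $I$ be the augmentation ideal of $\FF_p[\Gamma]$ and set $\Lambda:=\FF_p[\Gamma]/I^{k+1}$. Conjugation makes $N_\eta$ a $\Lambda$-module, and as such it is generated by $\tau_\eta$.

Let $L$ be the compositum of $\QQ(\mu_p)$ with the extension of $\QQ$ that has Galois group $\Gamma$. Write $S'$ for the set of places consisting of $p$, $\infty$ and the conductors of $S$. We define $\cL$ to be the maximal elementary abelian $p$-extension of $L$ that is unramified outside $S'$.

This field satisfies Theorem \ref{governing}(i). Indeed, $\#S\leq 2r$ and so $[L:\QQ]$ is bounded. By class field theory, the Galois group of the maximal pro-$p$ extension of $\QQ(\mu_p)$ unramified outside $S'$ has a bounded number of generators. The same is then true of its open subgroup corresponding to $L$, and $\Gal(\cL/L)$ is the Frattini quotient of this subgroup.

Let $\mathcal{Z}$ be the group of $1$-cocycles $G_\QQ\to\Hom(\Lambda,\mu_p)$ that are unramified outside $S'$. Each of them factors through $\Gal(\cL/\QQ)$. An element $\lambda$ of $I^k\Lambda$ is fixed by $G_\QQ$, and so for $y$ in $\mathcal{Z}$ the map $y_\lambda:g\mapsto y(g)(\lambda)$ is a cocycle with values in $\mu_p$.

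\subsection{Changing the auxiliary prime}
For $\alpha$ in $S$ let $\nu_\alpha$ be the unramified element of $H^1(\QQ_{\ell_\alpha},\FF_p)$ that sends $\sigma_\alpha$ to $1$.

\begin{definition}\label{def mod}
A {\it modification} of type $c$ consists of an element $\lambda_\alpha$ of $I^k\Lambda$ for each $\alpha$ in $S$ and an element $h$ of $G_{\QQ(\mu_p)}$ with image in $\Gamma^{(k+1)}$, such that for all $y$ in $\mathcal{Z}$ one has
\begin{equation}\label{mod eq}
c\cdot\log\bigl(y(h)(1)\bigr)+\sum_{\alpha\in S}\inv_{\ell_\alpha}(\nu_\alpha\cup y_{\lambda_\alpha})=0.
\end{equation}
\end{definition}

Such an element $h$ acts trivially on $\Hom(\Lambda,\mu_p)$. It follows that $((-\lambda_\alpha)_\alpha,h^{-1})$ is also a modification.

\begin{proposition}\label{twisting}
Let $((\lambda_\alpha)_\alpha,h)$ be a modification of type $c$. Let $\eta$ and $\eta'$ be prime characters of type $c$, with distinct conductors outside $S'$, such that $\sigma_{\eta'}=\sigma_\eta h$ in $\Gal(\cL/\QQ)$. Then there is an isomorphism $\Gamma_{\eta'}\to\Gamma_\eta$ which induces the identity on $\Gamma$, sends $\tau_{\eta'}$ to $\tau_\eta$ and, for each $\alpha$ in $S$, sends the pair $(\tau_\alpha,\sigma_\alpha)$ to a conjugate of $(\tau_\alpha,\sigma_\alpha\cdot(\lambda_\alpha\tau_\eta))$.
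\end{proposition}

\begin{proof}
We twist the projection $f:G_\QQ\to\Gamma_\eta$ by a cocycle, as one does in solving embedding problems. Let $q$ and $q'$ be the two conductors. Set $N:=N_\eta$, written additively, and write $\tau$ for the image of $\tau_\eta$ in $N$. The module $N$ is unramified outside $S'$.

The element $\sigma_\eta$ fixes $\tau$ because $q\equiv 1\pmod p$, and so does $\sigma_{\eta'}$ because $h$ acts trivially on $N$. We can therefore define classes $z_v$ in $H^1(\QQ_v,N)$, for $v$ in $S'\cup\{q,q'\}$, by
\[ z_q:=-(\log\eta)\,\tau,\qquad z_{q'}:=(\log\eta')\,\tau,\qquad z_{\ell_\alpha}:=\nu_\alpha\cdot\lambda_\alpha\tau,\qquad z_p:=0,\qquad z_\infty:=0.\]

We claim that there is a cocycle $z:G_\QQ\to N$, unramified outside $S'\cup\{q,q'\}$, that has class $z_v$ at each $v$ in $S'$ and differs from $z_q$ and $z_{q'}$ by unramified classes. By Poitou--Tate duality \cite[Chapter I, Theorems 2.6 and 4.10]{Milne}, this is so provided that $\sum_v\inv_v(z_v\cup y)=0$ for each cocycle $y:G_\QQ\to\Hom(N,\mu_p)$ that is unramified outside $S'$.

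The surjection $\Lambda\to N$ that sends $1$ to $\tau$ lets us regard such a cocycle $y$ as an element of $\mathcal{Z}$. The places $q$ and $q'$ together contribute
\[ c\cdot\log\bigl(y(\sigma_\eta h)(\tau)\bigr)-c\cdot\log\bigl(y(\sigma_\eta)(\tau)\bigr)=c\cdot\log\bigl(y(h)(\tau)\bigr),\]
since $\sigma_\eta$ fixes both $\tau$ and $\mu_p$. The required equality is therefore (\ref{mod eq}), and the claim is proved.

Define a homomorphism $f':G_\QQ\to\Gamma_\eta$ by $f'(g):=z(g)f(g)$. It agrees with $f$ modulo $N$. It is unramified at $q$, and it sends $\tau_{\eta'}$ to $\tau$. At $p$ it is conjugate to $f$ and so is unramified. At $\ell_\alpha$ it is conjugate to the product of $f$ with the unramified homomorphism that sends $\sigma_\alpha$ to the central element $\lambda_\alpha\tau$.

Thus $f'$ factors through $G_{S\cup\{\eta'\}}$, and hence through $\Gamma_{\eta'}$. Its image contains a conjugate of each member of a generating set of the $p$-group $\Gamma_\eta$, so it is surjective. The same argument for the inverse modification gives a surjection in the other direction. As the groups are finite, $f'$ induces an isomorphism.
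\end{proof}

We now express this in terms of random presentations. For $\beta_1,\dots,\beta_k$ in $S$, the element $(\tau_{\beta_1}-1)\cdots(\tau_{\beta_k}-1)\tau_\eta$ of $N_\eta$ is the value at the inertia generators of the commutator
\begin{equation}\label{commutator}
[x_{\beta_1},[x_{\beta_2},\dots[x_{\beta_k},x_\eta]\dots]]\in F^{(k+1)}.
\end{equation}
Given a modification, we write each $\lambda_\alpha$ as a sum of such monomials and let $\delta_\alpha$ be the product of the corresponding commutators. We also fix an element $\delta_\eta$ of $F_S^{(k+1)}$ whose value in $\Gamma$ is the image of $h$.

\begin{corollary}\label{law}
In the situation of Proposition \ref{twisting}, $m(\eta')$ is the expected value of the quantity obtained from $\Pi$ by replacing each element $s_\alpha$ of the random presentation for $S\cup\{\eta\}$ by $s_\alpha\delta_\alpha$.
\end{corollary}

\begin{proof}
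Identify $x_{\eta'}$ with $x_\eta$, and identify $\Gamma_{\eta'}$ with $\Gamma_\eta$ by Proposition \ref{twisting}. The kernel of $\theta$ maps onto the kernel of $\overline F\to\Gamma_\eta$. Hence the data in Lemma \ref{dependence} are obtained by conjugating the pairs $(\tau_\alpha,\sigma_\alpha)$ and $(\tau_\eta,\sigma_\eta N_\eta)$ by independent uniform elements of $\Gamma_\eta$ and then choosing uniform lifts.

On passing from $\eta$ to $\eta'$, the conjugacy class of each of these pairs changes by multiplying the second entry by the value of $\delta_\alpha$, respectively $\delta_\eta$. Since $\Gamma_\eta^{(k+2)}$ is trivial, the value of a word in $F^{(k+1)}$ is central and is unchanged when the generators are replaced by conjugates. Multiplication by $\delta_\alpha$ therefore carries a uniform lift for $\eta$ to a uniform lift for $\eta'$.
\end{proof}

\subsection{The proof of Theorem \ref{governing}}
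Claim (i) was proved in \S\ref{finite quotient}. By Remark \ref{compat} we are free to change the place above the conductor of $\eta'$. Claim (ii) is therefore Corollary \ref{law} for the trivial modification.

To prove claim (iii) we construct a modification that multiplies $\Pi$ by a constant $\xi\neq 1$. Write $\beta_i:=\alpha_i^0$ for $i$ in $T$. In each construction, $\delta_\alpha$ will be trivial unless $\alpha$ is $\eta$ or one of the $\beta_i$, and it will be a product of commutators in which each $\beta_i$ other than $\alpha$ occurs once and $\alpha$ does not occur. Such a commutator becomes trivial when any of its letters is set equal to $1$. Hence only the matrix at the vertex $\omega=0$ can change.

At this vertex we use the formula
\[ \chi(\partial[g,g'])=(1-\chi(g'))\chi(\partial g)+(\chi(g)-1)\chi(\partial g'),\]
which is valid for each Fox derivative $\partial$. Consider a commutator $[x_0,[x_1,\dots[x_{k-1},x_k]\dots]]$ of distinct generators, each of which is sent to $\zeta$ by $\chi$. Under $\chi$ its derivatives with respect to $x_{k-1}$ and $x_k$ become $-\pi^k$ and $\pi^k$, and the others vanish. Multiplying $s_{\alpha_i}$ by such a commutator, not involving $x_{\alpha_i}$, thus changes two off-diagonal entries $M_{ij}$ by $\mp\pi^k$ modulo $\pi^{k+1}$ and leaves $M_{ii}$ unchanged.

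\subsubsection{The case of odd $p$}
Choose distinct $i,j\leq r$ with $b_{ij}\neq 0$, and let $T$ contain $i$ and $j$. Let $\lambda_{\beta_i}$ be the product of the elements $\tau_{\beta_l}-1$ for $l$ in $T\setminus\{i\}$, ordered so that the factor with $l=j$ comes last. Set all other $\lambda_\alpha$ equal to zero.

We find $h$ by an evaluation argument that is standard in the theory of Euler systems (see \cite{R} and \cite[\S3.3]{BS}). Let $H^1$ be the quotient of $\mathcal{Z}$ by the coboundaries. The group $\Gal(L/\QQ)$ is the product of $\Gamma$ and $\Gal(\QQ(\mu_p)/\QQ)$. The second factor has order prime to $p$ and has no non-zero fixed vector in $\Hom(\Lambda,\mu_p)$. Restriction to $G_L$ is therefore injective on $H^1$. Since restricted cocycles are $G_\QQ$-equivariant and $1$ generates $\Lambda$, the map
\[ H^1\to\Hom(\Gal(\cL/L),\FF_p);\quad y\mapsto\bigl(g\mapsto\log(y(g)(1))\bigr)\]
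is also injective. Every linear form on $H^1$ is thus given by evaluation at an element of $G_L$. In particular, there exists $h$ in $G_L$ that satisfies (\ref{mod eq}).

We can take $\delta_\eta=1$. The only entry of $M(\ba^0,\eta)$ that changes is then $M_{ij}$, and so $\xi=\zeta^{-b_{ij}}\neq 1$. The image of $h$ in $\Gal(\cL/\QQ)$ has odd order, so it is trivial on all quadratic subfields.

\subsubsection{The case $p=2$}
Order $T$ as $i_0,\dots,i_k$, in a way to be specified below, and set
\[ \delta_\eta:=[x_{\beta_{i_0}},[x_{\beta_{i_1}},\dots[x_{\beta_{i_{k-1}}},x_{\beta_{i_k}}]\dots]].\]
Let $h$ be the value of this word at the elements $\tau_\alpha$ of $G_\QQ$. As $h$ is a commutator, it is trivial on all quadratic fields. Let $\lambda_\alpha$ be obtained from the image of $\partial\delta_\eta/\partial x_\alpha$ in $\Lambda$ by applying the anti-involution $\gamma\mapsto\gamma^{-1}$. Then $\lambda_\alpha$ belongs to $I^k\Lambda$, and for $y$ in $\mathcal{Z}$ one has
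\[ \log\bigl(y(h)(1)\bigr)=\sum_{\alpha\in S}\log\bigl(y(\tau_\alpha)(\lambda_\alpha)\bigr).\]
The cup product of $\nu_\alpha$ with a quadratic character of $\QQ_{\ell_\alpha}$ is non-zero precisely when that character is ramified. The term indexed by $\alpha$ is therefore $\inv_{\ell_\alpha}(\nu_\alpha\cup y_{\lambda_\alpha})$. This proves (\ref{mod eq}).

The anti-involution reverses monomials of degree $k$. The innermost letter $\beta_k$ of a commutator (\ref{commutator}) in $\delta_{\beta_i}$ is thus the first letter of a monomial in the leading term of $\delta_\eta-1$ that ends in $\beta_i$. It follows that, for distinct $i,j$ in $T$, the entry $M_{ij}$ changes by $2^k$ times the number of monomials of the Lie bracket
\[ [X_{i_0},[X_{i_1},\dots[X_{i_{k-1}},X_{i_k}]\dots]]\]
that begin with $X_j$ and end with $X_i$. If $u=1$, then in addition the entries $M_{ti_{k-1}}$ and $M_{ti_k}$ change by $2^k$.

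If $k=1$, this gives $\log\xi=\widetilde b_{i_0i_1}$. Since the symbol is detectable, we can choose $T$ so that this is non-zero.

Assume now that $k\geq2$. Each monomial has $X_{i_0}$ at one end, and what remains is a monomial of the inner bracket. The number of monomials of the inner bracket that end in $X_{i_l}$ is $2^{k-1-l}$ for $1\leq l<k$ and is $1$ for $l=k$. The same holds for those that begin with $X_{i_l}$. The number of monomials from $X_j$ to $X_i$ is therefore odd exactly when $\{i,j\}$ is $\{i_0,i_{k-1}\}$ or $\{i_0,i_k\}$. Hence
\[ \log\xi=\widetilde b_{i_0i_{k-1}}+\widetilde b_{i_0i_k}.\]
The function $\widetilde b$ is not constant on the edges of the complete graph on $\{1,\dots,r\}$, and so it takes different values on some two edges with a common vertex. We choose $i_0$, $i_{k-1}$ and $i_k$ accordingly, and the other members of $T$ arbitrarily. Then $\xi\neq 1$. This completes the proof of Theorem \ref{governing}. \qed

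\section{Equidistribution}

In this section we combine Theorem \ref{governing} with the Chebotarev density theorem in order to prove the results stated in the introduction.

\subsection{Character sums}
We use the following theorem of Thorner and Zaman \cite[Theorem 1.1]{TZ}. The description of the secondary term by a character of order at most two follows from Stark's theorem \cite[Theorem 3]{Stark} on simple real zeros.

\begin{theorem}\label{cheb}
There are absolute constants $c_1,c_2>0$ with the following property. Let $\cL\neq\QQ$ be a Galois extension of $\QQ$ of degree $d$, and set $Q:=d^d\,|{\rm disc}(\cL)|$. For $x\geq Q^{c_1}$, the number of primes up to $x$ with Frobenius in a given conjugacy class $\mathcal{K}$ is
\[ \frac{\#\mathcal{K}}{d}\bigl(\Li(x)-\chi_1(\mathcal{K})\Li(x^{\beta})\bigr)\Bigl(1+O\bigl(e^{-c_2\ln x/\ln Q}+e^{-(c_2\ln x/d)^{1/2}}\bigr)\Bigr).\]
Here $\beta<1$ is the exceptional zero of the zeta function of $\cL$, and $\chi_1$ is a character of $\Gal(\cL/\QQ)$ of order at most two. The term involving $\beta$ is omitted if there is no exceptional zero.
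\end{theorem}

In the setting of Theorem \ref{one prime thm}, we regard $M(\ba,\eta)$ for each $\ba$ as a random matrix, with $\eta$ uniform in $\cQ(x)$ and the presentation random.

\begin{proposition}\label{char sums}
Let $1\leq k\leq r-1$, and let $\psi$ be a character of $V_k$ with detectable symbol. Assume Hypothesis \ref{hyp}, that $\#P_i\geq n$ for all $i$, and that $x\geq Y^n$. Then
\[ \EE_{\ba}\,\bigl|\EE\,\psi(M(\ba,\eta))\bigr|^2\]
tends to zero as $n\to\infty$, uniformly in $x$ and in the sets $P_i$.
\end{proposition}

\begin{proof}
Choose $T$ as in Theorem \ref{governing}. For any function $g$ from $\prod_iP_i$ to the unit circle, applying the Cauchy--Schwarz inequality once for each coordinate in $T$ gives the box norm inequality (cf.\ \cite{Gow})
\begin{equation}\label{box}
|\EE_\ba\, g(\ba)|^{2^{k+1}}\leq\EE_{\square}\prod_{\omega\in\{0,1\}^T}g(\ba^\omega)^{(-1)^{\sum_i\omega_i}},
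\end{equation}
where $\square$ runs over all $T$-cubes whose $i$-th entries belong to $P_i$.

Choose $\eta$ uniformly in $\cQ(x)$, and then the random presentation for $P_1\cup\dots\cup P_r\cup\{\eta\}$. This gives a random function $f(\ba):=\psi(M(\ba,\eta))$. Let $f'$ be an independent copy of $f$. By Remark \ref{compat}, the quantity to be bounded is the expected value of $\EE_\ba f(\ba)\overline{f'(\ba)}$. We apply (\ref{box}) to $f\overline{f'}$ and use Jensen's inequality. The degenerate cubes form a proportion at most $r/n$ of all cubes. Using Remark \ref{compat} again, we obtain
\[ \Bigl(\EE_{\ba}\bigl|\EE\,\psi(M(\ba,\eta))\bigr|^2\Bigr)^{2^{k+1}}\leq\frac rn+\max_{\square}\,\bigl|\EE_{\eta\in\cQ(x)}\,m(\eta)\bigr|^2,\]
where the maximum is over non-degenerate cubes.

Fix such a cube and a type $c$, and let $\cL$ be the field given by Theorem \ref{governing}. The conductors of $\cQ(x)$ are the primes in $(Y,x]$ with Frobenius in a certain coset $H$ of $\Gal(\cL/\QQ(\mu_{2p}))$. This coset is stable under multiplication by $h$, and $\chi_1(h)=1$. Theorem \ref{governing}(iii) therefore implies
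\[ \sum_{\phi\in H}m(\phi,c)=\sum_{\phi\in H}\chi_1(\phi)m(\phi,c)=0.\]
By Theorem \ref{governing}(i) the degree of $\cL$ is bounded, and so $\ln Q=O_{p,r}(\ln Y)$. Since $x\geq Y^n$ and $|m(\eta)|\leq1$, Theorem \ref{cheb} shows that the sum of $m(\eta)$ over $\cQ(x)$ is $o(x/\ln x)$ as $n\to\infty$, uniformly in the cube. As $\#\cQ(x)\gg x/\ln x$, the result follows.
\end{proof}

\subsection{The proof of Theorem \ref{one prime thm}}
For a matrix $M$ over $O$ define $n_k(M)$ as in \S\ref{app markov}. By Proposition \ref{presentation} one has $n_k(K_{\ba,\eta})=n_k(M(\ba,\eta))$ for all $k\geq 1$ and for every presentation.

Let $e_k$ be the indicator function of the set of matrices $M$ that reduce to $R$ and satisfy $n_l(M)=n_l$ for $1\leq l\leq k$. Fix $k$ with $1\leq k\leq r-1$. Set $U:=\pi^kV_k$, and let $U'$ be the subgroup of elements $\pi^kE$ for which the bilinear form $E$ vanishes on $W'(R)\times W(R)$. By Lemma \ref{markov}, the function
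\[ e_{k+1}-P(n_{k+1}\mid n_k)\,e_k\]
is well-defined on $V_k$, is invariant under translation by $U'$ and has mean zero on each coset of $U$. Its Fourier expansion therefore involves only characters $\psi$ that are trivial on $U'$ and non-trivial on $U$, with coefficients of absolute value at most one.

The symbol of such a character is a non-zero element of $W'(R)\otimes W(R)$, and so is detectable because $R$ is generic. The number of characters is bounded in terms of $p$ and $r$. Proposition \ref{char sums} now shows that
\[ \EE_\ba\bigl|\EE\,e_{k+1}(M(\ba,\eta))-P(n_{k+1}\mid n_k)\,\EE\,e_k(M(\ba,\eta))\bigr|\]
tends uniformly to zero as $n\to\infty$. The theorem follows by combining these estimates for $k=1,\dots,r-1$. \qed

\subsection{Ordering by conductor}\label{conductor}
We first recall what is known about R\'edei matrices when $t\geq2$ is fixed. As in Theorem \ref{exact thm}, we count tuples with $\ell_1<\dots<\ell_t$ and $\ell_1\cdots\ell_t\leq X$.

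\begin{proposition}[Gerth \cite{G82,G84,G87b}]\label{gerth prop}\
\begin{itemize}
\item[(i)] The number of tuples is asymptotic to $\kappa X(\ln\ln X)^r/(r!\ln X)$, where $\kappa=1$ if $p$ is odd and $\kappa=1/2$ if $p=2$.
\item[(ii)] If $p$ is odd, then as $X\to\infty$ the symbols $\rho_{ij}$ with $i\neq j$ become independent and uniformly distributed. If $p=2$, the same is true of the symbols $\rho_{ij}$ with $i<j$ together with the classes of $\ell_1,\dots,\ell_r$ modulo $4$.
\item[(iii)] As $t\to\infty$, the density $d_t(n)$ tends to the $\mu_u$-measure of the set of modules $A$ with $\dim A/\pi A=n$.
\end{itemize}
\end{proposition}

In particular, the densities $d(R)$ exist. The fields in $\cC_t(X)$ in which $p$ ramifies number $O(X(\ln\ln X)^{r-1}/\ln X)$, and so they can be ignored.

\begin{proof}[Proof of Theorem \ref{exact thm}]
Set $Z:=X^{1/\ln\ln X}$. The sum of $1/\ell_\alpha$ over prime characters of conductor at most $Z$ is asymptotic to $\ln\ln X$. If $\ell_r\leq Z$, then the number of choices of $\alpha_t$ is asymptotic to $\kappa X/(\ell_1\cdots\ell_r\ln X)$. By Proposition \ref{gerth prop}(i), almost all tuples therefore satisfy $\ell_r\leq Z$.

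Fix $\varepsilon$ in $(0,1)$ and let $n$ be as in Theorem \ref{one prime thm}. Divide the prime characters according to which interval $(y,(1+\varepsilon)y]$ contains the conductor, where $y$ runs over powers of $1+\varepsilon$. If $p=2$, divide each part further according to the conductor modulo $4$. If $p$ is odd, divide it into $p-1$ sets, each containing one character of each conductor.

All but finitely many of the resulting sets have at least $n$ elements. The sum of $1/\ell_\alpha$ over each interval is bounded. Hence, for almost all tuples, $\alpha_1,\dots,\alpha_r$ lie in sets $P_1,\dots,P_r$ that have at least $n$ elements and belong to different intervals $(y_i,(1+\varepsilon)y_i]$ with $y_i\leq Z$.

Fix such sets and put $x:=X/(y_1\cdots y_r)$. Hypothesis \ref{hyp} holds, and $x\geq Y^n$ if $X$ is large. For each $\ba$ in $\prod_iP_i$, the set of permitted characters $\alpha_t$ differs from $\cQ(x)$ by a proportion $O_r(\varepsilon)+o(1)$. We apply Theorem \ref{one prime thm} to each choice of $P_1,\dots,P_r$ and add the results. This proves the claim up to an error $O_r(\varepsilon)$, and $\varepsilon$ is arbitrary.
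\end{proof}

\begin{proof}[Proof of Theorem \ref{gerth thm}]
The second assertion follows by summing Theorem \ref{exact thm} over the generic matrices $R$ with $\dim W(R)=n_1$, since by Lemma \ref{generic lemma} the remaining matrices have total density $O((3/4)^t)$.

For the first assertion, set $n_k:=\dim\pi^{k-1}A/\pi^kA$. If $t$ is large, then $n_{t-1}=0$, and so $\pi A_K\simeq A$ if and only if $n_k(K)=n_k$ for $1\leq k<t$. The measure $\mu_u$ is the limit, as $r\to\infty$, of the law of $\coker(M^{\rm T})$ for a Haar-random $(r+u)\times r$ matrix $M$ over $O$ (see \cite{FW} and \cite{KP1}). Lemma \ref{markov} and Proposition \ref{gerth prop}(iii) therefore give
\[ \mu_u(A)=\lim_{t\to\infty}d_t(n_1)\prod_{k\geq1}P(n_{k+1}\mid n_k).\]
The first assertion now follows from the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Set $n_k:=\dim\pi^kA/\pi^{k+1}A$, so that $n_1<r$ and $n_r=0$. Choose a matrix $R$ of rank $r-n_1$ whose last row is $(1,\dots,1)$. It is generic by the proof of Lemma \ref{generic lemma}, and $d(R)>0$ by Proposition \ref{gerth prop}(ii). Each factor $P(n_{k+1}\mid n_k)$ is positive, so the claim follows from Theorem \ref{exact thm}.
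\end{proof}

\appendix
\section{Some linear algebra}

\subsection{Elementary divisors}\label{app markov}
Let $M$ be an $(r+u)\times r$ matrix over $O$ with reduction $R$. For $k\geq1$ we write $n_k(M)$ for the number of its $r$ elementary divisors that are divisible by $\pi^k$. This integer depends only on $M$ modulo $\pi^k$.

\begin{lemma}\label{markov}
Let $k\geq 1$, and let $E$ be an $(r+u)\times r$ matrix over $\FF_p$. The integer $n_{k+1}(M+\pi^kE)$ depends only on $M$ and on the restriction of the bilinear form $E$ to $W'(R)\times W(R)$. If $E$ is uniformly random, then it is equal to $m$ with probability $P(m\mid n_k(M))$.
\end{lemma}

\begin{proof}
Set $n:=n_k(M)$. After changing bases, $M$ is the direct sum of a square diagonal matrix $M_0$, whose entries have valuation less than $k$, and an $(n+u)\times n$ matrix $\pi^kM_1$. Let $E_1$ be the block of $E$ in the position of $M_1$. The basis vectors that index this block reduce to elements of $W'(R)$ and $W(R)$.

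The off-diagonal blocks of $M+\pi^kE$ are divisible by $\pi^k$, and the inverse of its first block has entries of valuation at least $1-k$. Clearing the off-diagonal blocks therefore changes the second block by a multiple of $\pi^{k+1}$. It follows that $n_{k+1}(M+\pi^kE)$ is the dimension of the right kernel of $M_1+E_1$ over $\FF_p$. Both claims are now clear.
\end{proof}

\subsection{The density of generic matrices}

\begin{lemma}\label{generic lemma}
The sum of $d(R)$ over all matrices $R$ that are not generic is $O((3/4)^r)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Assume first that $p$ is odd, so that $R$ is uniformly distributed. Suppose that the last row and all columns of $R$ are non-zero, and let $B$ be a non-zero element of $W'(R)\otimes W(R)$. The last basis vector does not lie in $W'(R)$, so one of the first $r$ rows of $B$ is non-zero. This row lies in $W(R)$, which contains no basis vector, and so it has at least two non-zero entries. Hence $B$ is detectable and $R$ is generic. The density in question is thus at most $p^{-r}+rp^{-r-1}$.

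Now assume that $p=2$. Let $D$ be the set of $i\leq r$ with $\ell_i\equiv 3\pmod 4$, let $1_D$ be its indicator vector, and let $R'$ be the square matrix formed by the first $r$ rows of $R$. By quadratic reciprocity, the $(i,j)$ entry of $R'+R'^{\rm T}$ is non-zero exactly when $i$ and $j$ are distinct elements of $D$. If $u=1$, it also shows that the rows of $R$ have sum $1_D^{\rm T}$.

By Proposition \ref{gerth prop}(ii), the set $D$ is uniformly random and, given $D$, the matrix $R'$ is a fixed matrix plus a uniformly random symmetric matrix. Each non-zero vector therefore lies in $\ker R'$ with probability $2^{-r}$.

Assume that $D$ is not empty and that $B=(b_{ij})$ is a non-zero element of $W'(R)\otimes W(R)$ that is not detectable. For $w$ in $W'(R)$ set $w':=(w_i+w_t)_{i\leq r}$, where $w_t:=0$ if $u=0$. Then $R'^{\rm T}w'=w_t1_D$, and so the map $w\mapsto w'$ is injective. Applying it to the columns of $B$ gives a non-zero square matrix $B'$ whose rows lie in $W(R)$. The off-diagonal entries of $B'+B'^{\rm T}$ are the elements $\widetilde b_{ij}$, which by assumption are all equal.

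If they are all zero, then $B'$ is symmetric. A non-zero column $v$ of $B'$ then satisfies $R'v=0$ and $R'^{\rm T}v\in\{0,1_D\}$. For $i$ in $D$ the $i$-th coordinate of $(R'+R'^{\rm T})v$ is $v_i+\sum_{j\in D}v_j$, and so $v$ is constant on $D$. There are at most $2^{r+1-\#D}$ such vectors. Given $D$, this case therefore has probability at most $2^{1-\#D}$, a bound that also covers the case of empty $D$. Its average over $D$ is $2(3/4)^r$.

If they are all one, then $B'+B'^{\rm T}$ has rank at least $r-1$, and so $\dim\ker R'\geq(r-1)/2$. The expected cardinality of $\ker R'$ is less than $2$, so this case has probability at most $2^{(3-r)/2}$. This is also $O((3/4)^r)$.
\end{proof}

\end{document}
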